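# The attenuated geodesic ray transform on analytic non-trapping manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the attenuated geodesic ray transform is solenoidally injective on every compact real-analytic non-trapping manifold with strictly convex boundary. The result holds in every dimension, for tensors of every order, and for every analytic connection and Higgs field. Nothing is assumed about conjugate points or convex foliations. This proves the conjecture of Paternain, Salo and Uhlmann for analytic metrics, and as a consequence for a residual set of smooth metrics.

## 1. Introduction

Let $(M,g)$ be a compact connected Riemannian manifold of dimension $n\ge2$ with smooth strictly convex boundary. Assume that it is *non-trapping*: every geodesic reaches the boundary in finite time. Let $X$ be the geodesic vector field on the unit sphere bundle $SM$.

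An *attenuation* is a function $\mathcal A(x,v)=A_x(v)+\Phi(x)$, where the one-form $A$ and the function $\Phi$ take values in complex $\kappa\times\kappa$ matrices. Put $D=X+\mathcal A$. For a maximal unit speed geodesic $\gamma:[0,T]\to M$, put
$$
I_{\mathcal A}f(\gamma)=\int_0^T U(t)f(\gamma(t),\dot\gamma(t))\,dt,\qquad \dot U=U\mathcal A(\gamma,\dot\gamma),\quad U(0)=\mathrm{Id}.
$$

Let $\mathcal P_m$ be the bundle whose fibre at $x$ consists of the $\mathbb C^\kappa$-valued polynomials of degree at most $m$, restricted to $S_xM$. Set $\mathcal P_{-1}=0$. A section of $\mathcal P_m$ is a pair of symmetric tensor fields of orders $m$ and $m-1$. The transform is *s-injective in degree $m$* if its kernel in $L^2(M;\mathcal P_m)$ is exactly $DH^1_0(M;\mathcal P_{m-1})$.

"Analytic" always means real-analytic, and analytic data are assumed to be analytic in a neighbourhood of $M$.

**Theorem 1.** *Let $(M,g)$ be non-trapping with strictly convex boundary, and let $g$ and $\mathcal A$ be analytic. Then $I_{\mathcal A}$ is s-injective in every degree $m\ge0$. If an element $f=Dw$ of the kernel is smooth, so is $w$. For $m=0$, the weight $U$ may be replaced by any invertible analytic matrix function on $SM$.*

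**Theorem 2.** *Fix $M$ and $\kappa$. Among the smooth pairs $(g,\mathcal A)$ for which $g$ is non-trapping with strictly convex boundary, those for which $I_{\mathcal A}$ is s-injective in every degree form a residual set in the $C^\infty$ topology. The same is true of the metrics $g$ when $\mathcal A=0$.*

### Previous results

Assylbekov [A] proved Theorem 1 for *simple* manifolds, $m=2$, and scalar attenuations $\Phi(x)$. Simplicity excludes conjugate points. Paternain, Salo and Uhlmann [PSU] conjectured that the unattenuated transform is s-injective on every non-trapping manifold with strictly convex boundary. The strongest results I know need an extra geometric hypothesis or restrict the dimension.

* **No conjugate points.** Analytic and generic simple manifolds are treated in [SU1, Z, A], simple surfaces in [PSU], and negatively curved simple manifolds with matrix attenuations in [PS]. Generic injectivity in all degrees for $n\ge3$ is proved in [CL].
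* **Enough geodesics without conjugate points.** The analytic and generic results of [SU2, FSU] require every covector to be conormal to such a geodesic. The general analytic regularity theorems [MST, CJR, HS] require the Bolker condition.
* **A strictly convex foliation, $n\ge3$.** See [UV] for functions, [SUV, HUZ] for tensors, and [PSUZ] for matrix attenuations with $m\le1$. Even simple manifolds need not have such a foliation [Am, La].
* **Analytic non-trapping surfaces.** The case $n=2$, $m=0$ of Theorem 1 is due to Mazzucchelli, Salo and Tzou [MST] for scalar weights, and to Chihara, Jathar and Railo [CJR] for matrix weights.

Theorem 1 removes all these restrictions in the analytic category. To my knowledge, Theorems 1 and 2 are new for $n\ge3$ even for the unattenuated transform of functions. We do not settle the conjecture for every smooth metric. We also prove no stability estimate; on surfaces with conjugate points, Sobolev stability can fail [MSU].

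### Method

A singularity of $f$ at $(x,\xi)$ can be hidden only if it is cancelled at a conjugate point along the geodesic in each direction $v\in\ker\xi$. For $n\ge3$ these directions form a connected sphere. If the cancelling singularities could be followed continuously from $v$ to $-v$, the first one along a geodesic would also be the last, which is absurd.

The difficulty is that a cancelling singularity may disappear on the way. We show that its disappearance produces a singularity in a similar but simpler problem, and that this descent must terminate.

Several ideas are borrowed. Restricting an FBI transform to an isotropic manifold and analysing it at a slower scale comes from second microlocalization [Sj, Le]. Lemma 4 adapts Sjöstrand's proof of the microlocal Holmgren theorem. Proposition 7(e) is a propagation statement of Bony–Schapira type [BS]. Section 5 uses the normal operator as in [SU1, A] and, for surfaces, convex functions as in [MST].

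## 2. Analytic preliminaries

We use the following properties of the analytic wave front set $WF_a$ [H, §§8.5–8.6].

* For an analytic submersion $\rho$, we have $WF_a(\rho^*u)\subset\rho^*WF_a(u)$.
* If $\rho$ is proper on $\operatorname{supp}u$, every covector in $WF_a(\rho_*u)$ has a pullback in $WF_a(u)$.
* Outside $WF_a(Xu)$, the set $WF_a(u)$ is characteristic for $X$ and is invariant along its bicharacteristics.
* (Holmgren.) If a smooth real function $\varphi$ attains its maximum over $\operatorname{supp}u$ at $p$, and $d\varphi(p)\ne0$, then $(p,d\varphi(p))\in WF_a(u)$.

### 2.1. Wave front sets of sequences

A *scale* is a positive sequence $\lambda=(\lambda_k)$ tending to infinity. A sequence $(x_k)$ is *moderate*, *small* or *null* if $\limsup\lambda_k^{-1}\log|x_k|$ is respectively $\le0$, $<0$ or $-\infty$. For sequences of functions, these words refer to the supremum on some neighbourhood of each point. We usually suppress $k$.

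By the two-constants theorem, a moderate sequence of holomorphic functions on a connected domain is small everywhere once it is small on a nonempty real open subset.

A *phase* at a covector $(s_0,\sigma)$ is an analytic germ $\phi$ with
$$\phi(s_0)=0,\qquad d\phi(s_0)=-i\sigma,\qquad \operatorname{Re}\phi\le-c|s-s_0|^2\quad(c>0).$$
We allow $\sigma=0$. An *amplitude* is a moderate sequence of holomorphic functions on a fixed complex neighbourhood of $s_0$.

Let $F$ be a sequence of vector-valued functions with moderate $L^1$ norms near $s_0$. We write $(s_0,\sigma)\notin WF_\lambda(F)$ if $\int_Be^{\lambda\phi}aF\,ds$ is small for all phases $\phi$ and amplitudes $a$. Here $B$ is a sufficiently small ball about $s_0$. The definition does not depend on $B$, on the coordinates, or on the positive analytic density $ds$.

**Lemma 3.** *Take coordinates with $s_0=0$, and fix one phase $\phi$. The following are equivalent.*

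*(a) $(0,\sigma)\notin WF_\lambda(F)$.*

*(b) $\int_Be^{\lambda\phi}s^{\alpha}F\,ds$ is small whenever the multi-indices satisfy $|\alpha_k|=o(\lambda_k)$.*

*(c) For every complex polydisc $\Omega$ about $0$ there are $B\subset\Omega$ and $c>0$ such that, for large $k$ and all holomorphic $a$ on $\Omega$,*
$$\Big|\int_Be^{\lambda\phi}aF\,ds\Big|\le e^{-c\lambda}\sup_\Omega|a|.$$

*(d) $\int_Be^{-i\lambda\zeta\cdot s-\lambda s^2}F\,ds$ is small, uniformly for $\zeta$ in a complex neighbourhood of $\sigma$.*

*Proof.* Clearly (a) implies (b).

Assume (b). There is $\epsilon>0$ such that, for large $k$, all the integrals in (b) with $|\alpha|\le\epsilon\lambda$ are at most $e^{-\epsilon\lambda}$. Otherwise a diagonal choice of $\alpha_k$ would contradict (b). Let $|a|\le1$ on $\Omega$, take $B$ small, and expand $a$ to order $\delta\lambda$. The Taylor polynomial contributes $O(C^{\delta\lambda}e^{-\epsilon\lambda})$, and the remainder contributes $2^{-\delta\lambda}e^{o(\lambda)}$. For small $\delta$ this gives (c).

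Property (c) is independent of the phase. Given another phase $\phi'$, put $\phi_t=\phi+t(\phi'-\phi)$. Since $\phi'-\phi=O(|s|^2)$, the integral with phase $\phi_t$ is moderate for $t$ in a complex neighbourhood of $[0,1]$. It is small near $t=0$, by (c) applied to $ae^{\lambda t(\phi'-\phi)}$. Both bounds are uniform for $|a|\le1$, so the two-constants theorem gives (c) at $t=1$.

Thus (c) implies (a). It also implies (d), on absorbing $e^{-i\lambda(\zeta-\sigma)\cdot s}$ into $a$. Finally, Cauchy's estimates in $\zeta$ show that (d) implies (b) for the phase $-i\sigma\cdot s-s^2$. ∎

Estimate (c) survives, with $c/2$ in place of $c$, a holomorphic change of $\phi$ of size at most $c/2$. In particular $WF_\lambda(F)$ is closed. For a constant sequence and $\lambda_k=k$, the nonzero part of $WF_\lambda$ is $WF_a$: condition (d) is the usual FBI criterion [Sj, §6], and (c) passes from integer to real $\lambda$.

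Suppose $F$ is moderate and is null outside a closed set $S$. If $K$ is compact and $\Psi:K\to[-\infty,\infty)$ is upper semicontinuous, then
$$
\limsup\lambda^{-1}\log\sup_K e^{\lambda\Psi}|F|\le\sup_{K\cap S}\Psi. \tag{2.1}
$$
Indeed, for any $t$ larger than the right side, $\{\Psi\ge t\}$ is compact and disjoint from $S$.

**Lemma 4.** *Let $F$ be moderate and null outside a closed set $S$, with $(s_0,0)\in WF_\lambda(F)$. Let $\psi$ be real-valued and analytic near $s_0$, with $\psi(s_0)=0$ and $\psi\le0$ on $S$. Then*
$$(s_0,0)\in WF_\lambda(e^{\lambda\zeta\psi}F)\qquad\text{whenever }\operatorname{Re}\zeta\ge0.$$
*In particular, taking $\zeta=-i$, we have $(s_0,d\psi(s_0))\in WF_\lambda(F)$.*

*Proof.* Take $s_0=0$. By Lemma 3 there is an amplitude $a$ such that
$$J(\zeta)=\int_Be^{\lambda\zeta\psi-\lambda s^2}aF\,ds$$
is not small at $\zeta=0$. Let $v$ be the upper semicontinuous regularization of $\limsup\lambda^{-1}\log|J|$. It is subharmonic, and (2.1) gives
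$$v(0)=0,\qquad v(\zeta)\le C\min(\operatorname{Re}\zeta,0)^2 .$$

Suppose the conclusion fails at $\zeta_0$. Lemma 3(c) gives $v<0$ near $\zeta_0$. By the maximum principle, $v<0$ in the open right half-plane. Comparison with the harmonic measure of an arc in a half-disc then gives $v\le-c\operatorname{Re}\zeta$ for $\zeta$ near $0$ with $\operatorname{Re}\zeta>0$. The mean of $v$ on a small circle $|\zeta|=t$ is therefore at most $-ct/\pi+Ct^2<0$. This contradicts $v(0)=0$. ∎

**Lemma 5.** *Let $F_k$ be holomorphic on a fixed neighbourhood of $0\in\mathbb C^b$, and let $\ell_k\ge\log\lambda_k$. Suppose that*
$$|F(s)|\le e^{\ell+C\lambda|\operatorname{Im}s|^2}$$
*for large $k$, and that $|F(0)|\ge e^{-\ell}$ for infinitely many $k$. If $\nu=o(\lambda)$ and $\nu^2/(\lambda\ell)\to\infty$, then $(0,0)\in WF_\nu(F)$.*

*Proof.* Note that $\ell=o(\nu)$. Suppose the conclusion is false. Put $H=\chi e^{-\nu s^2}F$, where the smooth cutoff $\chi$ equals $1$ on a small ball $B$. Then
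$$\widehat H(\omega)=\int_Be^{-i\omega\cdot s-\nu s^2}F\,ds+O(e^{-c\nu}).$$
By Lemma 3(d), there is $\delta>0$ such that this is $O(e^{-c\nu})$ for $|\omega|\le\delta\nu$.

For $|\omega|\ge\delta\nu$, translate $B$ by $-i\epsilon(\nu/\lambda)\omega/|\omega|$. The lateral boundary contributes $O(e^{-c\nu})$. On the translated ball the integrand is at most
$$\exp\big(\ell-(\delta\epsilon-(C+1)\epsilon^2)\nu^2/\lambda\big).$$
Choosing $\epsilon$ small, we obtain $\sup|\widehat H|=O(e^{-c\nu^2/\lambda})$.

Cauchy's estimates on polydiscs of radius $1/\lambda$ also give $|\widehat H(\omega)|\le e^{C'\ell}(1+|\omega|)^{-2b-2}$. Integrating the geometric mean of the two bounds yields $|F(0)|\le e^{C''\ell-c\nu^2/(2\lambda)}$ for all large $k$. This contradicts the lower bound. ∎

### 2.2. Polar sets

Manifolds are analytic, Hausdorff, of pure dimension and, unless stated otherwise, second countable. They may be disconnected.

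Call a subset of a $b$-manifold *polar* if in every chart it is a pluripolar subset of $\mathbb R^b\subset\mathbb C^b$. When $b=0$, only the empty set is polar. We use the following facts; see [K, §4.7 and Chapter 5] for (P1) and (P4).

**(P1)** Polar sets have empty interior, and countable unions of polar sets are polar. The zero set of a nonzero analytic function on a connected manifold is polar.

**(P2)** A subset of the image of an analytic submersion is polar if and only if its preimage is polar.

**(P3)** An analytic map between manifolds of equal dimension sends polar sets to polar sets.

**(P4)** (Siciak.) A compact set $K\subset\mathbb R^b$ is non-polar if and only if there is $C$ such that $\|Q\|\le e^{C\deg Q}\sup_K|Q|$ for all polynomials $Q$. Here $\|Q\|$ is the supremum on the complex unit ball.

For (P2), work in product coordinates and either pull back a plurisubharmonic function or restrict it to a suitable slice. For (P3), use the constant rank theorem where the rank is maximal. The remaining set lies in countably many analytic hypersurfaces, whose images are polar by induction on the dimension of the source.

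## 3. Cancellations

### 3.1. Diagrams

A *diagram* consists of analytic maps $O\xleftarrow{\pi}P\xrightarrow{\rho}\Lambda$, analytic involutions $\iota$ of $P$ and $\Lambda$, and a continuous function $\tau:P\to\mathbb R$, such that:

* $\pi$ is a proper surjective submersion with connected fibres of positive dimension;
* $\pi\iota=\pi$, $\rho\iota=\iota\rho$ and $\tau\iota=-\tau$;
* $\tau$ is injective on each fibre of $\rho$.

A *web* is a diagram in which $\rho$ is a local diffeomorphism.

We need one other example. Enlarge $M$ slightly to a non-trapping manifold with strictly convex analytic boundary, so that geodesics leaving $M$ do not return. Let $N$ be its interior. Let $\mathcal G$ be the manifold of maximal oriented geodesics in $N$, parametrized by their entry vectors. For $n\ge3$, the *geodesic diagram* is
$$N\leftarrow SN\to\mathcal G .$$
Here $\iota$ reverses direction, and $\tau$ is the signed time from the midpoint of the geodesic.

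Let $U$ be the analytic solution of $XU=U\mathcal A$ on $SN$ that equals the identity at entry. For the last assertion of Theorem 1, let $U$ be the given weight and set $\mathcal A=U^{-1}XU$; the special form of $\mathcal A$ is never used when $m=0$.

Given a web or the geodesic diagram, put
$$\hat O=T^*O\setminus0,\qquad\hat\Lambda=T^*\Lambda\setminus0,\qquad \hat P=\{(p,\xi,\eta):\ \pi^*\xi=\rho^*\eta\ne0\text{ in }T_p^*P\}.$$
With the projections $\hat\pi,\hat\rho$ and the induced $\iota,\tau$, this is again a diagram. The canonical one-forms $\theta$ of $\hat O$ and $\hat\Lambda$ have the same pullback to $\hat P$.

Moreover, $\hat\rho$ is an immersion. For a web this is clear, and $\hat\pi$ has the same fibres as $\pi$.

For the geodesic diagram, the fibres of $\hat\pi$ are the spheres $\{v:\xi(v)=0\}\cong S^{n-2}$, which are connected because $n\ge3$. The symplectic form identifies a covector at $\gamma\in\mathcal G$ with a normal Jacobi field $J$. Its pullback at time $t$ annihilates the fibre of $\pi$ exactly when $J(t)=0$. Such zeros are simple, so $\hat\rho$ is an immersion. Distinct points of $\hat P$ with the same image lie over conjugate points.

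### 3.2. Cancellations and singular points

A sequence $F$ on $P$ is *fibrewise holomorphic* if the following holds in local coordinates $(x,z)$ with $\pi(x,z)=x$. Up to a small error, $F$ is the restriction of a moderate sequence of continuous functions that are defined for real $x$ and complex $z$, and are holomorphic in $z$.

A *cancellation* on a web is a sequence of continuous functions $F:P\to\mathbb C^\kappa$, with a scale $\lambda$, such that:

**(C1)** all $F_k$ are supported in one closed set on which $\rho$ is proper;

**(C2)** $F$ is fibrewise holomorphic;

**(C3)** $\rho_*F(y)=\sum_{\rho(p)=y}F(p)$ is small.

A *cancellation* on the geodesic diagram is a constant sequence $F=Uf$, with $\lambda_k=k$, where $f\in L^2(M;\mathcal P_m)$ is extended by zero and $I_{\mathcal A}f=0$. Thus $\rho_*F=0$, where $\rho_*$ now denotes integration along geodesics.

For $c=(p,\xi,\eta)\in\hat P$ we define a *local piece* $F^c$ of $\rho_*F$ near $\rho(p)$.

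*On a web*, let $F^c=F\circ\rho^{-1}$, using the local inverse through $p$. Shifting the $z$-contour in Lemma 3(d) by $-i\epsilon\sigma_z$ shows that
$$
\text{every covector in }WF_\lambda(F)\text{ annihilates the fibre of }\pi. \tag{3.1}
$$

*On the geodesic diagram*, call a geodesic ball $B\Subset N$ *simple* if its closure lies in a chart, is strictly convex and has no conjugate points. For $(x,v)\in SB$, let $R_Bf(x,v)$ be the integral of $Uf$ over the chord of $B$ through $(x,v)$. Choose a simple ball containing $\pi(p)$, and define $F^c$ by $F^c\circ\rho=R_Bf$ near $p$.

Suppose that a compactly supported $F_1\in L^2(SN)$ is, near each point of an orbit $\gamma$, a finite sum of analytic functions multiplied by $L^2$ functions of $x$. The pullback and pushforward rules give
$$
WF_a(\rho_*F_1)\cap T^*_\gamma\mathcal G\subset\hat\rho\big(\hat P|_{\operatorname{supp}F_1}\big). \tag{3.2}
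$$
This applies to $F$ multiplied by cutoffs that locally depend only on $x$. Hence two choices of $B$ change $F^c$ by a function whose analytic wave front set omits $\hat\rho(c)$.

In both cases, call $c$ *singular* if $\hat\rho(c)\in WF_\lambda(F^c)$. Let $\Sigma$ be the set of singular points. One local piece serves for all nearby $c$, so $\Sigma$ is closed. It lies over a closed set on which $\rho$ is proper, so $\hat\rho|_\Sigma$ is proper and has finite fibres.

If $c_1,\dots,c_l$ are the singular points over $q\in\hat\Lambda$, then
$$
q\notin WF_\lambda(F^{c_1}+\dots+F^{c_l}). \tag{3.3}
$$
To see this, subtract from $\rho_*F$ the local pieces at the finitely many points of $\hat\rho^{-1}(q)$ over the support of $F$. By (3.1) or (3.2), the remainder is regular at $q$. So are $\rho_*F$ and the pieces at nonsingular points.

The core of the paper is the following statement.

**Theorem 6.** *A cancellation on a web, or on the geodesic diagram with $n\ge3$, has no singular points.*

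### 3.3. The FBI transform of a cancellation

Embed $\Lambda$ analytically in a Euclidean space, using the Grauert–Morrey theorem. Write a covector as $q=(y_q,\eta_q)$, with $\eta_q$ tangent to $\Lambda$ at $y_q$. Then $\theta=\eta_q\cdot dy_q$, and
$$\phi(y,q)=-i\eta_q\cdot(y-y_q)-(y-y_q)^2$$
is a phase at $q$. A *global amplitude* is a sequence of polynomials on the Euclidean space that is moderate on its complexification.

Fix a cancellation $F$ and a global amplitude $a$. For $c$ near $c_0\in\hat P$, consider
$$
\int e^{\lambda\phi(y,\hat\rho(c))}a(y)F^{c_0}(y)\,dy, \tag{3.4}
$$
integrated over a fixed small neighbourhood of the base point of $\hat\rho(c_0)$. By Lemma 3(c), these locally defined sequences agree on overlaps up to small errors. Glue them with a locally finite partition of unity independent of $a$. We obtain a moderate sequence $G^a$ on $\hat P$, whose $k$th term depends on $a$ only through $a_k$.

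**Proposition 7.**

*(a) $G^a$ is small outside $\Sigma$. For each $c\in\Sigma$ there is $a$ such that $G^a(c)$ is not small.*

*(b) If $c_1,\dots,c_l$ are the singular points over $q$, then $\sum_jG^a(c_j')$ is uniformly small when the points $c_j'$ are near $c_j$ and have a common image under $\hat\rho$.*

*(c) Let $c(s)$ be an analytic map into $\hat P$ that pulls $\theta$ back to zero. Locally, up to a small error, $G^a(c(s))$ extends holomorphically with the bound $e^{o(\lambda)+C\lambda|\operatorname{Im}s|^2}$.*

*(d) $G^a$ is fibrewise holomorphic for $\hat\pi$.*

*(e) $\Sigma=\hat\pi^{-1}(W)$ for a closed set $W\subset\hat O$.*

*Proof.* Parts (a) and (b) follow from Lemma 3 and (3.3). For the second assertion of (a), use some of the ambient coordinates as local coordinates. The monomials in Lemma 3(b) are then global amplitudes.

For (c), put $q(s)=\hat\rho(c(s))$. Since $\eta_q\cdot\partial_sy_q=0$, we have $\partial_s\phi(y,q(s))=O(|y-y_{q(s)}|)$ for real $s$. Therefore
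$$\operatorname{Re}\phi(y,q(s+it))\le-|y-y_{q(s)}|^2+C|t|\,|y-y_{q(s)}|+C|t|^2\le C'|t|^2.$$
Insert this in (3.4).

For (d), take coordinates $(x,z)$ on $P$, centred at the base point of $c_0$, with $\pi(x,z)=x$. Take coordinates $c=(x_c,\xi_c,\omega)$ on $\hat P$ with $\hat\pi(c)=(x_c,\xi_c)$. Write the base point of $c$ as $(x_c,z_c)$, and put
$$\Psi_c(x,z)=\phi(\rho(x,z),\hat\rho(c)).$$
At $(x_c,z_c)$ this function vanishes and has differential $-i\xi_c\cdot dx$. These identities persist for complex $\omega$.

Let $H$ be the quadratic part of $\Psi_{c_0}$ at the origin. For real $Y$ we have $\operatorname{Re}H(Y)=-|d\rho(Y)|^2$. We claim that there is a real linear map $\Theta$ such that
$$
(x,z)\longmapsto\operatorname{Re}H(x,z+i\Theta x)\quad\text{is negative definite.} \tag{3.5}
$$

For a web, take $\Theta=0$. In the geodesic case, the kernel of $\operatorname{Re}H$ is $\mathbb RX$. Differentiating $X\Psi_{c_0}=0$ in a constant $z$-direction $V$ gives
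$$2H(V,X)=i\xi_{c_0}(\partial_Vv),$$
where $H(\cdot,\cdot)$ is the associated bilinear form. The vectors $\partial_Vv$ fill $v^\perp$, so we can choose $V$ with $H(V,X)=i$. Choose a linear function $t=t(x)$ with $t(X)=1$, and write $Y=tX+Y'$ with $Y'\in\ker t$. Then
$$\operatorname{Re}H(Y+i\epsilon tV)\le-c|Y'|^2-2\epsilon t^2+C\epsilon|t||Y'|+C\epsilon^2t^2 .$$
For small $\epsilon>0$, this proves (3.5) with $\Theta x=\epsilon t(x)V$.

Fix a small $\delta>0$, and then a much smaller ball $B$ in the $x$-variable. Up to a small error, $G^a(c)$ is the integral of $e^{\lambda\Psi_c}(a\circ\rho)F$ against an analytic density over $B\times\{|z|\le\delta\}$. Indeed, this domain and the one given by (3.4) agree over a neighbourhood of $\rho(0)$, and elsewhere $\operatorname{Re}\Psi_c$ is bounded above by a negative constant.

Replace $F$ by its extension holomorphic in $z$. In both cases this extension is bounded by $e^{o(\lambda)}$ times an integrable function of $x$. Translate the $z$-contour by $z_c+i\Theta(x-x_c)$. The lateral boundary terms are small, because $\operatorname{Re}\Psi_{c_0}(0,z)<0$ on $|z|=\delta$. The translated integral is holomorphic in $\omega$. By (3.5) and Taylor's formula, its phase has nonpositive real part for real $(x_c,\xi_c)$ and complex $\omega$ near their values at $c_0$. This proves (d).

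For (e), suppose that a fibre of $\hat\pi$ contains a nonsingular point. Every $G^a$ is small near that point. By (d), the two-constants theorem and connectedness, every $G^a$ is small on the whole fibre. By (a), the fibre misses $\Sigma$. ∎

## 4. The descent

A *symmetry* of a web is a triple of analytic vector fields $Y_O,Y_P,Y_\Lambda$ related by $\pi$ and $\rho$. Symmetries are *independent* if their fields $Y_O$ are linearly independent at every point.

An *almost cancellation* on a web, at scale $\nu$, is a sequence $F$ of continuous functions that satisfies (C1), satisfies (C2) with null errors, and admits closed sets $S\subset P$ and $E\subset\Lambda$ such that:

**(A1)** $S$ is not polar, $F$ is null outside $S$, and $(p,0)\in WF_\nu(F)$ for every $p\in S$;

**(A2)** $E$ is polar, and $\rho_*F$ is null outside $E$.

By (C1) and (A1), $\rho|_S$ is proper.

### 4.1. Restriction to isotropic manifolds

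**Lemma 8.** *Suppose that a cancellation on a web or on the geodesic diagram has a singular point. Then some web $O'\leftarrow P'\to\Lambda'$ with $\dim O'\le\dim O$ carries an almost cancellation. If the original diagram is a web with $r$ independent symmetries, we can arrange that either $\dim O'<\dim O$ or the new web has $r+1$ independent symmetries.*

*Proof.* **Step 1: the new web.** Each of the $r$ symmetries gives functions $\xi(Y_O)$ on $\hat O$ and $\eta(Y_\Lambda)$ on $\hat\Lambda$, with the same pullback to $\hat P$. In the geodesic case take $r=0$. Call an analytic submanifold of $\hat O$ or $\hat\Lambda$ *integral* if $\theta$ and the differentials of these $r$ functions restrict to zero on it. Integral submanifolds are isotropic.

Let $d$ be the largest dimension of an integral submanifold $Z\subset\hat O$ for which $Z\cap W$ is non-polar in $Z$. Points of $W$ qualify, so $d$ exists, and $d\le\dim O$. Fix a connected such $Z$ of dimension $d$. Let $e$ be the fibre dimension of $\hat\pi$.

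Let $\mathfrak O$ be the space of germs of integral $d$-submanifolds of $\hat O$. Let $\mathfrak L$ be the space of germs of analytic $(d+e)$-submanifolds of $\hat\Lambda$. The germs of any one submanifold form an open set. With this topology both spaces are analytic manifolds, immersed by their base point maps, and they are Hausdorff by the identity theorem. They may have uncountably many components. Each component carries a Riemannian metric and is therefore second countable.

Put $\mathfrak P=\mathfrak O\times_{\hat O}\hat P$, with first projection $\pi'$. Define $\rho':\mathfrak P\to\mathfrak L$ by sending $(Z',c)$ to the image under $\hat\rho$ of the germ of $\hat\pi^{-1}(Z')$ at $c$. This is a local diffeomorphism. The map $\mathfrak P\to\hat P$ is injective on each fibre of $\rho'$. Hence $\iota$ and $\tau$ induce maps with the properties required of a diagram.

The preimage under $\rho'$ of a component of $\mathfrak L$ is second countable. Indeed, it is covered by local sections, each determined by one basic open set of that component and one basic open set of $\hat P$ on which $\hat\rho$ is an embedding.

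Start with the component of $\mathfrak P$ over $Z$. Alternately add the components of $\mathfrak L$ meeting the image and the components of $\mathfrak P$ meeting the preimage. After countably many steps we obtain second countable unions of components $P'$ and $\Lambda'$ with $P'=\rho'^{-1}(\Lambda')$. Since $\pi'$ has connected fibres, $P'$ is a union of fibres. With $O'=\pi'(P')$ we have a web. Every component of $\Lambda'$ meets $\rho'(P')$, so it consists of integral germs by analytic continuation.

**Step 2: the sets $S$ and $E$.** Let $S\subset P'$ be the preimage of $\Sigma$. It is closed, and it is non-polar by (P2). Let $E$ consist of those $L\in\Lambda'$ for which some singular point over the base point of $L$ is not the image of a point of $\rho'^{-1}(L)$.

Fix a germ in $\Lambda'$ with base point $q$, and let $c_1,\dots,c_l$ be the singular points over $q$. By properness, there are disjoint neighbourhoods $\mathcal V_j$ of $c_j$ and a neighbourhood $\mathcal U$ of $q$ with
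$$\Sigma\cap\hat\rho^{-1}(\mathcal U)\subset\bigcup_j\mathcal V_j .$$
We may assume that $\hat\rho$ embeds each $\mathcal V_j$ as a closed submanifold of $\mathcal U$ defined by analytic equations. Represent the germ by a connected integral submanifold $L\subset\mathcal U$. For each $j$, exactly one of the following holds.

1. $L\not\subset\hat\rho(\mathcal V_j)$. Then $L\cap\hat\rho(\mathcal V_j)$ is polar in $L$, by (P1).

2. $L$ lifts to $\mathcal V_j$, and $\hat\pi$ has maximal rank greater than $d$ on the lift. The set where the rank is not maximal is polar. Elsewhere $\hat\pi$ is locally a submersion onto an integral manifold of dimension greater than $d$. That manifold meets $W$ in a polar set, by the choice of $d$. By (P2), $L\cap\hat\rho(\mathcal V_j\cap\Sigma)$ is polar in $L$.

3. $L$ lifts to $\mathcal V_j$, and $\hat\pi$ has rank at most $d$ on the lift. The rank is then exactly $d$, since $\dim L=d+e$. The lift is locally of the form $\hat\pi^{-1}(Z')$, with $Z'$ integral of dimension $d$. It therefore defines a section of $\rho'$ over $L$.

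In cases 1 and 2, the identity theorem shows that no germ of $L$ has a preimage under $\rho'$ lying over $\mathcal V_j$. Thus $E\cap L$ is the union of the sets $L\cap\hat\rho(\mathcal V_j\cap\Sigma)$ for these $j$. Hence $E$ is closed and polar. The part of $S$ over $L$ is a closed subset of the finitely many sections from case 3, so $\rho'|_S$ is proper.

**Step 3: the sequence and its scale.** Choose a sequence $(p_j)$ dense in $S$, with every term repeated infinitely often. We regard $G^a$ as a sequence on $P'$ by pullback. By Proposition 7(a), there are global amplitudes $a^{(j)}$ and increasing indices $k_j$ with
$$|G^{a^{(j)}}_{k_j}(p_j)|\ge e^{-\lambda_{k_j}/j},\qquad\sup_{|y|\le j}|a^{(j)}_{k_j}(y)|\le e^{\lambda_{k_j}/j},$$
where $y$ is complex. Set $a_{k_j}=a^{(j)}_{k_j}$, and $a_k=0$ for all other $k$. Then $a$ is a global amplitude, and none of the sequences $G^a(p_j)$ is small.

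Choose a continuous cutoff $\chi$ equal to $1$ near $S$, with $\rho'$ proper on its support. Put $F'=\chi G^a$. By Proposition 7 and Step 2, $F'$ is fibrewise holomorphic, $F'$ is small outside $S$, and $\rho'_*F'$ is small outside $E$.

Only countably many $o(\lambda)$ exponents are needed to express the following bounds:

* the bounds on the fibrewise extensions, in a countable family of charts covering $P'$;
* the bounds of Proposition 7(c) near each $p_j$, which apply since $\theta$ vanishes on $P'$;
* the lower bounds at each $p_j$ along a subsequence.

Choose $\ell=o(\lambda)$, with $\ell\ge\log\lambda$, that eventually dominates each of these exponents. Put $\nu=\lambda(\ell/\lambda)^{1/3}$. Then $\ell=o(\nu)$, $\nu=o(\lambda)$ and $\nu^2/(\lambda\ell)\to\infty$.

At scale $\nu$, the fibrewise extensions remain moderate and every $\lambda$-small sequence is null. Lemma 5 gives $(p_j,0)\in WF_\nu(F')$. Since wave front sets are closed, the same holds at every point of $S$. Thus $F'$ is an almost cancellation.

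**Step 4: symmetries.** Suppose the original diagram is a web and $d=\dim O$. Then $d+e=\dim\Lambda$, so $O'$ and $\Lambda'$ are immersed Lagrangians.

The cotangent lifts of the $r$ symmetries are the Hamiltonian vector fields of functions that are locally constant on these Lagrangians. They are therefore tangent to them. The radial vector fields are tangent too, since $\theta$ restricts to zero. The corresponding local flows act compatibly on $\hat O$, $\hat P$ and $\hat\Lambda$, and give $r+1$ symmetries of the new web. They are independent: the first $r$ project to independent fields on $O$, while the radial field is vertical and nonzero. ∎

### 4.2. Removing the polar set

**Lemma 9.** *A web that carries an almost cancellation also carries a cancellation with a singular point.*

*Proof.* Let $F,\nu,S,E$ be as in (A1) and (A2). Let $S^*$ be the set of points all of whose neighbourhoods meet $S$ in a non-polar set. It is closed, and $S\setminus S^*$ is polar by (P1). In particular $S^*\ne\emptyset$.

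**Step 1: $S^*$ is not open.** Suppose it is. Then $\rho|_{S^*}$ is a proper local diffeomorphism, hence a finite covering of its image. Call a point of $S^*$ *first* if it minimizes $\tau$ on its fibre in $S^*$, and *last* if it maximizes $\tau$ there.

Both $S^*$ and the set of first points are open and closed in $P$. They are therefore unions of fibres of $\pi$, and so are invariant under $\iota$. But $\iota$ exchanges first and last points. Every first point is thus last, and $\rho|_{S^*}$ is injective.

Since polar sets have empty interior, we can choose $p\in S^*$ with $\rho(p)\notin E\cup\rho(S\setminus S^*)$. It is the only point of $S$ in its fibre. By (A1) and (A2), $F$ is null near $p$. This contradicts $(p,0)\in WF_\nu(F)$.

Since $S^*$ is closed and not open, some coordinate ball in its complement touches it. We obtain $p_*\in S^*$ and a real-valued analytic function $\varphi$ near $p_*$ with
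$$
\varphi(p_*)=0,\qquad d\varphi(p_*)\ne0,\qquad\varphi\le0\ \text{ on }S^*. \tag{4.1}
$$

**Step 2: polynomial multipliers.** Put $b=\dim\Lambda$. Using an embedding of $\Lambda$, choose an analytic map $\beta:\Lambda\to\mathbb R^b$ such that $s=\beta\circ\rho$ gives coordinates centred at $p_*$. Let $B$ be a small closed ball about $p_*$ in these coordinates, of radius less than $1$.

Let $K_j$ and $K_j'$ be compact exhaustions of $\Lambda$ and $P\setminus S^*$. By (P3), the compact set
$$E_j=\beta(E\cap K_j)\cup\beta\rho(S\cap K_j')$$
is polar. For large $j$, the set $S\cap B\cap\{|s|\le1/j\}$ is compact and non-polar. Let $C_j\ge1$ be a constant for it in (P4), and put $T_j=j^2C_j$.

Apply (P4) to $E_j$ and take real or imaginary parts. This gives a real polynomial $Q_j$ of degree at most some $d_j\ge1$ with
$$\|Q_j\|=1,\qquad|Q_j|\le e^{-jT_jd_j}\ \text{ on }E_j .$$
Define
$$F^{(j)}_k=(Q_j\circ\beta\circ\rho)^{\lceil\nu_k/d_j\rceil}F_k .$$
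The multiplier is constant on the fibres of $\rho$. By (2.1),
$$
\limsup_{k}\ \nu_k^{-1}\log\Big(\sup_{K_j}|\rho_*F^{(j)}_k|+\sup_{K_j'}|F^{(j)}_k|\Big)\le-jT_j. \tag{4.2}
$$

**Step 3: a lower bound.** Let $s_j$ maximize
$$\psi_j(s)=d_j^{-1}\log|Q_j(s)|-T_js^2$$
on $S\cap B$. The choice of $C_j$ gives $\psi_j(s_j)\ge-2T_j/j^2$. Since $|Q_j|\le1$ on $B$, we have $|s_j|^2\le2/j^2$. Thus $s_j$ is interior to $B$ for large $j$. Also $Q_j(s_j)\ne0$, so $\psi_j$ is analytic near $s_j$.

Fix $j$. By (2.1), the sequence
$$\widetilde F=e^{-\nu\psi_j(s_j)-T_j\nu s^2}F^{(j)}$$
is moderate on all of $B$. Near $s_j$ it equals $e^{\nu(\psi_j-\psi_j(s_j))}F$ times an amplitude whose reciprocal is also an amplitude. Lemma 4 with $\zeta=1$ gives $(s_j,0)\in WF_\nu(\widetilde F)$.

By Lemma 3(b), there are functions
$$a^{(j)}_k=(s-s_j)^{\alpha_k}e^{-\nu_k(s-s_j)^2},\qquad|\alpha_k|=o(\nu_k),$$
such that, for infinitely many $k$,
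$$
\Big|\int_Be^{-T_j\nu_ks^2}a^{(j)}_kF^{(j)}_k\,ds\Big|\ge e^{-(1+2T_j/j^2)\nu_k}. \tag{4.3}
$$
We may integrate over all of $B$ here because $\widetilde F$ is moderate on $B$.

**Step 4: a diagonal sequence.** Cover $P$ by countably many relatively compact charts in which (C2) holds with uniform bounds. For each $j$, choose $k=k_j$ satisfying (4.3) and so large that:

* $\nu_k\ge d_j$ and $\nu_k\ge|\alpha_k|$;
* the sum of suprema in (4.2) is at most $e^{-(j-1)T_j\nu_k}$;
* in the first $j$ charts, the fibrewise extension of $F_k$ is at most $e^{\nu_k}$, and the error is at most $e^{-jT_j\nu_k}$.

Put $F'_j=F^{(j)}_{k_j}$, with scale $\mu_j=T_j\nu_{k_j}$.

We have $|Q_j(s)|\le\max(1,|s|)^{d_j}$ for complex $s$. On a complex neighbourhood of any fixed chart, the multiplier is therefore bounded by $e^{C\nu_{k_j}}=e^{o(\mu_j)}$. It follows that $F'$ satisfies (C1)–(C3) at scale $\mu$ and is null outside $S^*$.

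The functions $a^{(j)}_{k_j}$ form an amplitude at scale $\mu$, and the right side of (4.3) is $e^{-o(\mu_j)}$. Thus $(p_*,0)\in WF_\mu(F')$. By (4.1) and Lemma 4,
$$(p_*,d\varphi(p_*))\in WF_\mu(F').$$
By (3.1), this nonzero covector defines a point of $\hat P$, and that point is singular. ∎

*Proof of Theorem 6.* Suppose that some cancellation has a singular point. By Lemmas 8 and 9, some web carries such a cancellation. Among these webs, choose one with $\dim O$ minimal and, subject to that, with the largest number $r\le\dim O$ of independent symmetries. Lemmas 8 and 9 give another such web, which has either smaller dimension or the same dimension and $r+1$ independent symmetries. This is a contradiction. ∎

## 5. Proof of Theorem 1

Let $f\in L^2(M;\mathcal P_m)$ satisfy $I_{\mathcal A}f=0$, and extend it by zero to $N$. Integration along geodesics gives $u\in L^2(SN)$, supported in $SM$, with $Du=-f$. Let $\Pi_m$ be the fibrewise orthogonal projection onto $\mathcal P_m$, and put
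$$u^+=(1-\Pi_{m-1})u .$$

It suffices to prove $u^+=0$. Indeed, the principal symbol of $D:\mathcal P_{m-1}\to\mathcal P_m$ is multiplication by $i\xi(v)$, which is injective. If $u^+=0$, ellipticity shows that $w=-u$ is an $H^1$ section of $\mathcal P_{m-1}$ supported in $M$. Thus $w\in H^1_0(M)$ and $Dw=f$. If $f$ is smooth, so is $w$, by regularity for the strongly elliptic Dirichlet problem $D^*Dw=D^*f$.

### 5.1. A local elliptic argument

The definitions of $\hat P$, $R_B$ and singular points, and the inclusion (3.2), also make sense for $n=2$. In this subsection $n\ge2$.

Let $B$ be a simple ball. By Gårding's inequality, $DH^1_0(B;\mathcal P_{m-1})$ is closed in $L^2$. Hence, on $B$,
$$f=h_B+Dw_B,\qquad D^*h_B=0,\qquad w_B\in H^1_0(B;\mathcal P_{m-1}).$$

**Lemma 10.** *If $x_0\in B$ and no point of $\hat P$ over $(x_0,\xi_0)$ is singular, then $(x_0,\xi_0)\notin WF_a(h_B)$.*

*Proof.* Put $\mathcal Nh=\Pi_m(U^*R_Bh)$. Since $R_Bh_B=R_Bf$, the hypothesis and the pullback and pushforward rules give $(x_0,\xi_0)\notin WF_a(\mathcal Nh_B)$.

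In an analytic trivialization,
$$\mathcal Nh(x)=\int_{S_xN}\int k(x,v,t)\,h(\exp_xtv)\,dt\,dv,$$
with $k$ analytic. The Schwartz kernel is analytic off the diagonal. Near the diagonal, with $z=y-x$, it has the form $|z|^{1-n}\tilde k(x,|z|,z/|z|)$, where $\tilde k$ is analytic up to $|z|=0$.

Expanding in $|z|$ writes the kernel as a geometrically convergent sum of homogeneous analytic kernels of degrees $1-n+j$, $j\ge0$. An operator with such a kernel is a classical analytic pseudodifferential operator of order $-1$ [BK]; compare [SU1, §3]. As in [A, Proposition 3.1], its principal symbol satisfies
$$\langle\sigma(\mathcal N)(x,\xi)h,h\rangle=2\pi\int_{S_xN}\delta(\xi(v))\,|U(x,v)h(v)|^2\,dv .$$

If this expression vanishes, $h$ vanishes on the equator $\xi(v)=0$. By parity, its homogeneous parts of degrees $m$ and $m-1$ both vanish on $\ker\xi$. They are therefore divisible by $\xi(v)$, so $h$ lies in the range of $\sigma(D)$.

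It follows that the second order operator
$$(-i\xi_0\cdot\partial_x)^3\mathcal N+DD^*$$
has positive definite principal symbol at $(x_0,\xi_0)$. Applied to $h_B$, it gives a distribution that is microlocally analytic there. Microlocal elliptic regularity for analytic pseudodifferential operators [SKK] proves the lemma. ∎

### 5.2. Dimension at least three

By Theorem 6 and Lemma 10, each $h_B$ is analytic in $B$. On overlaps, $D(w_B-w_{B'})$ is analytic, so $w_B-w_{B'}$ is analytic by ellipticity. Whether $u+w_B$ is analytic near a given point of $SN$ therefore does not depend on $B$.

The equation
$$X\big(U(u+w_B)\big)=-Uh_B$$
propagates this property along geodesics. It holds outside $SM$, where $u=0$ and we may take $w_B=0$. Every geodesic leaves $M$, so it holds everywhere.

Consequently $u^+=(1-\Pi_{m-1})(u+w_B)$ is analytic on the connected manifold $SN$. It vanishes outside $SM$, so $u^+=0$.

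### 5.3. Dimension two

A non-trapping surface with strictly convex boundary has a smooth strictly convex function [BGL], [PSUZ, Lemma 2.2]. Take such a function $\varphi$ on $\overline N$.

Suppose that $K=\pi(\operatorname{supp}u^+)$ is nonempty, and let $x_0$ maximize $\varphi$ on $K$. Then $\xi_0=d\varphi(x_0)\ne0$. Otherwise $x_0$ would be a strict local minimum of $\varphi$, hence isolated in $K$, which is impossible for $u^+\in L^2$.

Choose a simple ball $B$ about $x_0$. If $\xi_0(v)=0$, strict convexity shows that the chord through $(x_0,v)$ meets $K$ only at $x_0$. Take $\chi\in C_c^\infty(B)$ equal to $1$ near $x_0$. Integrating $X(\chi Uu)$ along chords gives
$$R_Bf=R_B\big((1-\chi)f+(X\chi)u\big).$$
Near the chord, the expression in parentheses is polynomial in $v$, and it vanishes near $x_0$. By (3.2), no point of $\hat P$ over $(x_0,\xi_0)$ is singular. Lemma 10 gives $(x_0,\xi_0)\notin WF_a(h_B)$.

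Put $\tilde u=u+w_B$, so that $X(U\tilde u)=-Uh_B$. We claim that
$$(x_0,v;\pi^*\xi_0)\notin WF_a(\tilde u)\qquad\text{for every }v\in S_{x_0}N.$$
If $\xi_0(v)\ne0$, this covector is noncharacteristic, and the claim follows.

If $\xi_0(v)=0$, consider its bicharacteristic over $B$. There are no conjugate points in $B$, so the bicharacteristic annihilates the fibres of $\pi$ only at $x_0$. It therefore avoids $WF_a(Uh_B)$. Away from $x_0$ it also avoids $WF_a(\tilde u)$, because $\tilde u$ is polynomial in $v$ there. Propagation of singularities proves the claim.

The same covectors are then absent from $WF_a(\Pi_{m-1}\tilde u)$, and hence from $WF_a(u^+)$. But $\varphi\circ\pi$ attains its maximum over $\operatorname{supp}u^+$ at some $(x_0,v)$. This contradicts Holmgren's theorem. Thus $u^+=0$, and Theorem 1 is proved. ∎

## 6. Proof of Theorem 2

The pairs $(g,\mathcal A)$ in question form an open subset of a Fréchet space, hence a Baire space. Fix an analytic structure on a neighbourhood of $M$. By the Grauert–Morrey theorem and polynomial approximation, the analytic pairs are dense.

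Identify sections of $\mathcal P_m$ with pairs of tensor fields, and fix background norms. We have the orthogonal decomposition $L^2=DH^1_0\oplus\ker D^*$. Thus s-injectivity fails exactly when some nonzero $f$ satisfies $D^*f=0$ and $I_{\mathcal A}f=0$. Let $Z_{m,j}$ be the set of pairs $(g,\mathcal A)$ that admit such an $f\in L^2(M;\mathcal P_m)$ with
$$\|f\|_{L^2}\le1,\qquad\|f\|_{H^{-1}}\ge1/j .$$

We show that $Z_{m,j}$ is closed. The condition $I_{\mathcal A}f=0$ is equivalent to the existence of $u\in L^2(SM)$ with
$$\int_{SM}u\cdot(-X+\mathcal A^{\mathsf T})\phi=-\int_{SM}f\cdot\phi\qquad\text{for all }\phi\in C^\infty(SM;\mathbb C^\kappa),$$
where we integrate with respect to Liouville measure. Moreover $\|u\|_{L^2}\le C\|f\|_{L^2}$, with $C$ locally uniform in $(g,\mathcal A)$.

Take a convergent sequence in $Z_{m,j}$, and identify the sphere bundles by radial projection. Pass to weak limits of the corresponding $f$ and $u$. The integral identity, the equation $D^*f=0$ and the upper bound on $f$ persist. The lower bound persists because $L^2\to H^{-1}$ is compact. Hence $Z_{m,j}$ is closed.

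By Theorem 1, $Z_{m,j}$ contains no analytic pair, so it is nowhere dense. The complement of $\bigcup_{m,j}Z_{m,j}$ is the required residual set. The same argument applies with $\mathcal A=0$ held fixed. ∎
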